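# The High-SNR Expansion of the Soft-Handoff Channel and the Derrida–Hilhorst Singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the per-cell sum-rate capacity of the fading soft-handoff uplink with one active user per cell. Levy, Somekh, Shamai and Zeitouni found its high-SNR slope and power offset, leaving an unquantified remainder. We determine that remainder without assuming that the fading has a density. When the two fading paths have different logarithmic means, it is equivalent to an explicit functional of two independent random series. This yields an expansion in integer powers of $1/P$, ending in a singular term of order $P^{-\alpha}$ whose amplitude we compute. When the means agree, the remainder is of order $1/\log P$, and we find the sharp moment condition for the next term. As an application we prove the Derrida–Hilhorst conjecture on products of random $2\times2$ matrices for every $\alpha>0$, including integer exponents and arithmetic laws.

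## I. Introduction

Joint decoding across base stations turns a cellular uplink into a single large multiple-access channel. Wyner's model [2] and its soft-handoff variant [3] keep only the interference between neighboring cells. In the soft-handoff model, the capacity is a normalized log-determinant of a random Hermitian Jacobi matrix.

Suppose one user per cell transmits with power $P$, and let $a,b$ be the two fading coefficients seen by a base station. The main theorem of Levy, Somekh, Shamai and Zeitouni [1] states that

$$C(P)=\log P+2\max(\mathbb E\log|a|,\mathbb E\log|b|)+o(1).\tag{1}$$

It assumes that $a$ and $b$ are independent, have square-integrable log-moduli, and have densities satisfying a support condition. It gives no rate, so it does not say how accurate the affine approximation is.

In this paper we identify the $o(1)$ term. There are two regimes. In the *unbalanced* regime the two expectations in (1) differ, and the remainder is typically governed by the positive root $\alpha$ of $\mathbb E|a/b|^{2\alpha}=1$, where $a$ is the weaker path. In the *balanced* regime the remainder decays only logarithmically. Together the results cover every law allowed in [1], as well as discrete laws and dependent pairs $(a,b)$.

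Allowing dependence has a consequence outside communication theory. The case $|a|^2+|b|^2=1$ is equivalent to the random field Ising chain, whose strong-coupling expansion was predicted by Derrida and Hilhorst [7]. To our knowledge, their singular term had been established only for $\alpha<1$ and compactly supported laws with a $C^1$ density [8].

Section II states the problem and the results. Section III compares them with earlier work. Applications are in Section IV and concluding remarks in Section V. The proofs are in the Appendix.

## II. Problem Statement and Main Results

### A. System Model

There are $M$ base stations and $M+1$ cells on a line. The channel matrix $H_M$ has size $M\times(M+1)$, with $a_n$ in position $(n,n)$, $b_n$ in position $(n,n+1)$, and zeros elsewhere. With unit Gaussian noise and channel state known at the receiver, the per-cell sum-rate capacity is

$$C_M(P)=\frac1M\,\mathbb E\log\det(I+PJ_M),\qquad J_M=H_MH_M^\dagger .\tag{2}$$

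The pairs $(a_n,b_n)$, $n\in\mathbb Z$, are i.i.d. with an arbitrary joint law. Put

$$A_n=|a_n|^2,\quad B_n=|b_n|^2,\quad Z_n=A_n/B_n,\quad Q_n=1/B_n,\quad \delta=1/P .$$

An omitted index means $n=0$. We use the following hypotheses.

- **(M$_p$)** $\ \mathbb E|\log A|^p+\mathbb E|\log B|^p<\infty$.
- **(Cr)** $\ \limsup_{|t|\to\infty}|\mathbb EZ^{it}|<1$.

Only (M$_1$) is assumed throughout. The hypotheses of [1] imply (M$_2$) and (Cr). Reversing the order of the rows and columns of $H_M$ exchanges $a$ and $b$, so we may and do assume $\mathbb E\log Z\le0$.

### B. Analysis Difficulty

The quantity $C_M(P)-\log P$ is the mean of $\log(\delta+\lambda)$ over the eigenvalues $\lambda$ of $J_M$. Rare long stretches on which the weaker path dominates produce eigenvalues close to zero. A formal expansion in $\delta$ involves the factors $(1-\mathbb EZ^j)^{-1}$ and breaks down once $\mathbb EZ^j\ge1$. When $\alpha>1$, the contribution of the small eigenvalues must therefore be extracted from beneath larger regular terms.

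### C. High-SNR Characterization

The starting point is (1) without the density assumptions.

**Proposition 1.** *The limit $C(P)=\lim_M C_M(P)$ exists. The remainder*

$$\Delta(\delta)=C(P)-\log P-\mathbb E\log B\tag{3}$$

*is positive and tends to $0$ as $\delta\to0$.*

Unless stated otherwise, asymptotic statements below refer to $\delta\to0$.

### D. Main Results

Suppose first that $\mathbb E\log Z<0$. The series

$$X=Q_0+Z_0Q_{-1}+Z_0Z_{-1}Q_{-2}+\cdots,\qquad Y=1+Z_1+Z_1Z_2+\cdots\tag{4}$$

converge almost surely, are independent, and do not involve $P$. Define

$$\Delta_0(\delta)=\mathbb E\log\frac{1+\delta XY}{1+\delta(X-Q)Y},\tag{5}$$

$$\alpha=\sup\{s>0:\ \mathbb EZ^s<1,\ \mathbb EQ^s<\infty\}\in[0,\infty],\tag{6}$$

with $\sup\emptyset=0$. For independent $a,b$ we have $\mathbb EZ^s=\mathbb EA^s\,\mathbb EQ^s$, so the moment conditions on $Q$ here and in Theorem 3 are then automatic.

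**Theorem 2** (unbalanced fading, arbitrary law). *Assume $\mathbb E\log Z<0$.*

a) *$\Delta_0\le\Delta$, and $\Delta/\Delta_0\to1$.*

b) *If $0<\alpha<\infty$, there is a polynomial $p$, equal to zero when $\alpha\le1$, such that*
$$\Delta(\delta)=\Delta_0(\delta)+p(\delta)+O(\delta^\beta)\qquad\text{for every }\beta<\alpha+\min(\alpha,1).$$

c) *There are numbers $c_j$, $1\le j<\alpha$, such that $\Delta(\delta)=\sum_{1\le j<s}c_j\delta^j+O(\delta^s)$ for every non-integer $s\in(0,\alpha)$. They are rational functions of the mixed moments of $(Z,Q)$. If $\alpha>1$, then $c_1=\mathbb EQ/(1-\mathbb EZ)$.*

Part a) includes the case $\alpha=0$, and part c) gives a complete asymptotic series when $\alpha=\infty$. In between, b) reduces the singular behavior of the capacity to that of (5).

Now suppose $\mathbb EZ^\alpha=1$ and $\mathbb EQ^\alpha<\infty$ for some $\alpha>0$. By convexity this is the number in (6). Put $m=\mathbb E[Z^\alpha\log Z]\in(0,\infty]$ and

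$$U(s)=\mathbb E[X^s-(X-Q)^s],\quad V(s)=\mathbb E[Y^s-(Y-1)^s],\quad K(s)=\frac{U(s)V(s)}{s\,m}.\tag{7}$$

These are finite on the line $\operatorname{Re}s=\alpha$, and $K(\alpha)>0$ exactly when $m<\infty$.

Call $\log Z$ *arithmetic* with span $d$ if $d>0$ is maximal such that $\log Z\in d\mathbb Z$ almost surely. In that case let $\mathcal S=\alpha+(2\pi i/d)\mathbb Z$. Otherwise let $\mathcal S=\{\alpha\}$.

**Theorem 3** (the singular term). *Assume $\mathbb E\log Z<0$, $\mathbb EZ^\alpha=1$ and $\mathbb EQ^\alpha<\infty$.*

a) *If $\alpha$ is not an integer,*
$$\Delta(\delta)=\sum_{1\le j<\alpha}c_j\delta^j+\sum_{s\in\mathcal S}\frac{\pi K(s)}{\sin\pi s}\,\delta^s+o(\delta^\alpha).$$
*The second sum is $\delta^\alpha$ times a constant or, in the arithmetic case, a continuous $d$-periodic function of $\log\delta$. If $m<\infty$, this factor never vanishes and has sign $(-1)^{\lfloor\alpha\rfloor}$.*

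b) *If $\alpha$ is an integer,*
$$\Delta(\delta)=\sum_{1\le j<\alpha}c_j\delta^j+(-1)^{\alpha-1}\big(K(\alpha)+o(1)\big)\,\delta^\alpha\log\frac1\delta .$$

c) *Assume also (Cr), and that $Z$ and $Q$ have a finite moment of some order above $\alpha$. Then the error terms improve to $O(\delta^{\alpha+\eta})$ for some $\eta>0$, after adding a term $c_\alpha\delta^\alpha$ in b).*

We turn to the balanced regime, which includes all channels in which $a$ and $b$ have the same law.

**Theorem 4** (balanced fading). *Assume $\mathbb E\log Z=0$ and $\sigma^2=\mathbb E\log^2Z>0$.*

a) *Under (M$_2$), $\Delta\log P\to\sigma^2/2$. If $\sigma^2=\infty$, then $\Delta\log P\to\infty$.*

b) *Under (M$_3$), there is a constant $\kappa$, given in Appendix D, such that*
$$\Delta=\frac{\sigma^2}{2(\log P+\kappa+o(1))}.$$

c) *If (Cr) holds and $A,B,1/A,1/B$ have a finite moment of some positive order, then for some $\eta>0$*
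$$\Delta=\frac{\sigma^2}{2(\log P+\kappa)}+O(P^{-\eta}).$$

d) *Assume (M$_2$) and $\mathbb E[\log^-B\,(\log^-A)^2]<\infty$. If $\mathbb E|\log Z|^3=\infty$, then $\sigma^2/(2\Delta)-\log P\to+\infty$.*

For independent $a,b$ satisfying (M$_2$), parts b) and d) show that (M$_3$) is necessary and sufficient for a finite $\kappa$.

## III. Background and Previous Results

For symmetric Rayleigh fading, Narula [4] computed $C(P)$ exactly from an explicit invariant law. After [1], the high-SNR analysis was extended to wider bands in [5] and to block and Markov channels in [6]. These extensions concern the slope and the offset, and the offset theorem of [6] excludes square blocks, which is our case. We claim no novelty for Proposition 1.

The closest results on the remainder concern the top Lyapunov exponent $\Lambda(\varepsilon)$ of the i.i.d. matrices

$$\begin{pmatrix}1&\varepsilon\\ \varepsilon Z_n&Z_n\end{pmatrix},\qquad 0<\varepsilon<1.\tag{8}$$

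When $\mathbb E\log Z<0$ and $\mathbb EZ^\alpha=1$, Derrida and Hilhorst [7] predicted an expansion in powers of $\varepsilon^2$ that is broken by a singular term at order $\varepsilon^{2\alpha}$. Genovese, Giacomin and Greenblatt [8] proved $\Lambda\sim c\,\varepsilon^{2\alpha}$ for $\alpha\in(0,1)$ and compactly supported laws with a $C^1$ density. Havret [9] proved the regular part of the expansion and gave bounds on the singular term. Theorem 2c) and Lemma 8 are counterparts of his regular expansion. Our new contributions in this regime are Theorem 2a), b) and Theorem 3.

When $\mathbb E\log Z=0$, put $t=\log(1/\varepsilon)$. The asymptotics $\Lambda\approx\kappa_1/(t+\kappa_2)$ were proved in [10] and extended in [13]. The latter assumes that a convolution power of the law of $\log Z$ has a density. Its error is $O(t^{4-\xi})$ under a moment of order $\xi>5$, and is exponentially small under an exponential moment. For $\xi>6$ that polynomial bound is finer than Theorem 4b), under stronger hypotheses.

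The value $\kappa_1=\sigma^2/4$ was found in [11] and [12]. The second paper listed in [11], which we have not consulted, also treats the centered Ising chain and may overlap with that case of Theorem 4. The authors of [13] ask whether $t^2(\Lambda-\kappa_1/t)$ can be unbounded without a fifth moment. Corollary 6 shows that the threshold is the third moment.

Several ingredients below come from earlier work.

- The series (4) are the perpetuities studied by Kesten [16], and the telescoping in Lemma 10 is Goldie's implicit renewal method [17].
- A product of two tail constants, as in (7), also appears for random walk in a random environment [18].
- The coboundary identity (21) is related to the way $\sigma^2$ is extracted in [12].

In [8], [10] and [13], the stationary law is approximated by gluing two limiting measures. We avoid that construction by using the exact identities of Lemma 7 and (21).

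## IV. Applications

**a) Rayleigh fading with an attenuated path.** Let $A$ and $B$ be independent exponentials with means $\vartheta\le1$ and $1$. The offset in (1) does not depend on $\vartheta$, but the remainder does.

For $\vartheta<1$, let $\alpha\in(0,1)$ solve $\vartheta^\alpha\pi\alpha=\sin\pi\alpha$. Theorem 3 gives

$$C(P)=\log P-\gamma+\frac{\pi K(\alpha)}{\sin\pi\alpha}P^{-\alpha}+O(P^{-\alpha-\eta}),$$

where $\gamma$ is Euler's constant. For example, $\alpha=1/2$ at $\vartheta=4/\pi^2$. For $\vartheta=1$, Theorem 4 gives the remainder $\pi^2/(6(\log P+\kappa))+O(P^{-\eta})$. This agrees with Narula's formula, for which $\kappa=-\gamma$.

**b) Nakagami fading.** Let $A,B$ be independent gamma variables with unit scale and shapes $\mu<\nu$. Then $\alpha=\nu-\mu$ and $m=\psi(\nu)-\psi(\mu)$, where $\psi=\Gamma'/\Gamma$. The beta–gamma identities (see [21]) give $1/X\sim\mathrm{Gamma}(\alpha)$ and $1/Y\sim\mathrm{Beta}(\alpha,\mu)$. Letting $s\uparrow\alpha$ in $U(s)=(1-\mathbb EZ^s)\mathbb EX^s$, and likewise for $V$, yields

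$$K(\alpha)=\frac{\Gamma(\nu)\,(\psi(\nu)-\psi(\mu))}{\alpha\,\Gamma(\alpha)^2\,\Gamma(\mu)}.$$

**c) Small eigenvalues.** Let $N$ be the limiting mean eigenvalue distribution of $J_M$. Its power-law exponent at zero was studied in [14], [15] for compactly supported hopping terms. Appendix E proves the exact asymptotics.

**Corollary 5.** *Under the hypotheses of Theorem 3, if $\log Z$ is not arithmetic and $m<\infty$, then $N([0,\lambda])\sim K(\alpha)\lambda^\alpha$ as $\lambda\downarrow0$.*

**d) The random field Ising chain.**

**Corollary 6.** *Let $Z>0$ be nonconstant with $\mathbb E|\log Z|<\infty$, and let $\varepsilon\to0$ in (8).*

i) *If $\mathbb EZ^\alpha=1$ for some $\alpha>0$, there are numbers $c_j'$ such that*

$$\Lambda(\varepsilon)-\sum_{1\le j<\alpha}c_j'\varepsilon^{2j}=
\begin{cases}\displaystyle\sum_{s\in\mathcal S}\frac{\pi V(s)^2}{m\,s\sin\pi s}\,\varepsilon^{2s}+o(\varepsilon^{2\alpha}),&\alpha\notin\mathbb N,\\[3mm]
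\displaystyle(-1)^{\alpha-1}\Big(\frac{2V(\alpha)^2}{m\alpha}+o(1)\Big)\varepsilon^{2\alpha}\log\frac1\varepsilon,&\alpha\in\mathbb N.\end{cases}$$

*The singular term is nonzero if and only if $m<\infty$.*

ii) *If $\mathbb E\log Z=0$ and $\sigma^2<\infty$, then $\Lambda(\varepsilon)\sim\sigma^2/(4\log(1/\varepsilon))$. The difference $\sigma^2/(4\Lambda(\varepsilon))-\log(1/\varepsilon)$ has a finite limit if $\mathbb E|\log Z|^3<\infty$, and tends to $+\infty$ otherwise.*

*Proof.* Take $A_n=Z_n/(1+Z_n)$, $B_n=1/(1+Z_n)$ and $1+\delta=(1-\varepsilon^2)^{-1/2}$. Multiply the matrices (8) successively on the left, and let $u_n$ be the $(1,2)$ entry after $n$ steps. Then $u_0=0$, $u_1=\varepsilon$ and

$$u_{n+1}=(1+Z_n)u_n-(1-\varepsilon^2)Z_nu_{n-1}.$$

Comparing with the three-term recursion for $\det(\delta+J_n)$ gives

$$u_{n+1}=\varepsilon(1+\delta)^{-n}\det(\delta+J_n)/(B_1\cdots B_n).$$

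The matrices are positive, so $u_n$ grows at rate $\Lambda$. Hence

$$\Lambda(\varepsilon)=\tfrac12\log(1-\varepsilon^2)+\Delta(\delta),\qquad\delta=\varepsilon^2/2+O(\varepsilon^4),\tag{9}$$

and $\delta$ is analytic in $\varepsilon^2$.

Here $Q=1+Z$, so $\mathbb EQ^\alpha<\infty$ in case i). Moreover $X+1$ has the law of $2Y$. With $W=(X-Q)/Z$ we have $X-1=Z(W+1)$, where $W$ is a copy of $X$ independent of $Z$. For $s\in\mathcal S$ it follows that

$$U(s)-2^sV(s)=(1-\mathbb EZ^s)\,\mathbb E[X^s-(X+1)^s]=0.$$

Theorem 3 and (9) now give i).

For ii), (M$_p$) is equivalent to $\mathbb E|\log Z|^p<\infty$. The mixed moment in Theorem 4d) is finite because $\max(A,B)\ge1/2$. Apply Theorem 4 and (9). ∎

## V. Concluding Remarks

We have determined the remainder in (1) to leading order for every law covered by [1]. When $\mathbb EZ^s=1$ has a positive root, we have expanded it through its first singular term. Channels with the same slope and offset can approach the affine approximation at very different speeds.

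We have not treated several simultaneously active users per cell, for which [1] leaves the explicit offset open. For balanced fading with infinite variance, we show only that the decay is slower than $1/\log P$.

## Appendix

The symbol $\lesssim$ denotes an inequality up to a constant that depends only on the fading law and on fixed parameters, never on $\delta$. In asymptotic estimates, $\delta$ is small.

### A. The Markov Chain and Proof of Proposition 1

The ratios $d_n=\det(\delta+J_n)/\det(\delta+J_{n-1})$ satisfy $d_1=\delta+A_1+B_1$ and

$$d_n=\delta+A_n+B_n-A_nB_{n-1}/d_{n-1}.$$

Writing $d_n=B_n(1+\delta x_n)$ turns this into

$$x_n=Q_n+Z_nw_{n-1},\qquad w_n=\frac{x_n}{1+\delta x_n},\tag{10}$$

started from $w_0=1/\delta$. This is the chain of [1] in different coordinates.

Both maps in (10) are increasing, and $w_n<1/\delta$. Start the recursion from $w_{-k}=1/\delta$. As $k\to\infty$, the values decrease to a stationary solution, from now on denoted $(x_n,w_n)$. It depends only on the fading up to time $n$, and

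$$Q_n\le x_n\le Q_n+Z_n/\delta,\qquad \delta\le1/w_n\le\delta+B_n.\tag{11}$$

Dominated convergence and Cesàro averaging show that $C_M(P)$ converges, with

$$\Delta(\delta)=\mathbb E\log(1+\delta x_0)=\mathbb E\log(x_0/w_0)>0.\tag{12}$$

The variables $v_n=\delta x_n$ satisfy $v_n=\delta Q_n+Z_nv_{n-1}/(1+v_{n-1})$. By construction they decrease as $\delta\downarrow0$. Their limits satisfy $v_n^*=Z_nv^*_{n-1}/(1+v^*_{n-1})$. On the event $v_0^*>0$, iteration gives

$$1/v_0^*\ge\sum_{k\ge0}(Z_0\cdots Z_{-k})^{-1}.$$

This series diverges almost surely, because a random walk with nonpositive mean does not tend to $+\infty$. Thus $v_0^*=0$, and $\Delta\to0$ by (11) and dominated convergence. ∎

### B. Proof of Theorem 2

Let $X_n$ and $Y_n$ be the shifts of (4), so that $X_n=Q_n+Z_nX_{n-1}$ and $Y_n=1+Z_{n+1}Y_{n+1}$. Write $x=x_0$, $w=w_{-1}$ and $W=X_{-1}$. Then

$$x=Q+Zw,\qquad X=Q+ZW,\tag{13}$$

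and $(w,W)$, $(Z,Q)$ and $Y$ are independent. We also have

$$w_n\le x_n\le X_n,\qquad w_n\to X_n\ \text{ a.s. as }\delta\to0.\tag{14}$$

For the bound, iterate $x_n\le Q_n+Z_nx_{n-1}$, ending with $w_{n-k-1}\le1/\delta$, and use $Z_n\cdots Z_{n-k}\to0$. For the limit, note that $\liminf_{\delta\to0} w_n$ is a nonnegative solution of the recursion for $X_n$, so it is at least $X_n$.

For $0<s<\alpha$, both $\mathbb EX^s$ and $\mathbb EY^s$ are finite. This follows from subadditivity if $s\le1$ and from Minkowski's inequality otherwise.

#### 1) An exact formula

For $t>0$ put

$$f(t)=\mathbb E\log\frac{1+\delta(Q+Zt)Y}{1+\delta ZtY},$$

so that $\Delta_0=\mathbb Ef(W)$.

**Lemma 7.** $\Delta=\mathbb Ef(w)$.

*Proof.* By (10), $1+\delta x_0Y_0=(1+\delta x_0)(1+\delta w_0Z_1Y_1)$. With $\xi_n=\log(1+\delta w_{n-1}Z_nY_n)$, this reads

$$\log\frac{1+\delta xY}{1+\delta ZwY}=\log(1+\delta x)+\xi_1-\xi_0 .$$

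The left side lies between $0$ and $\log(1+1/(Aw))$, which is integrable by (11). Hence $\xi_1-\xi_0$ is integrable.

Since $\xi_0$ and $\xi_1$ have the same law, $\xi_1\wedge k-\xi_0\wedge k$ has mean zero. It is dominated by $|\xi_1-\xi_0|$, so $\mathbb E(\xi_1-\xi_0)=0$. Now use (12). ∎

#### 2) Proof of a)

Differentiation gives

$$-tf'(t)=\mathbb E\left[\frac{\delta ZtY}{1+\delta ZtY}\cdot\frac{\delta QY}{1+\delta(Q+Zt)Y}\right].\tag{15}$$

So $f$ decreases, and $\Delta\ge\Delta_0$ by (14).

Since $1-1/u\le\log u$, the second factor in (15) has mean at most $f(t)$. Therefore $-tf'(t)\le f(t)$, the function $tf(t)$ is nondecreasing, and

$$\Delta_0\ge f(1)\,\mathbb E\min(1,1/W).$$

The same observation at $t=1$ gives

$$f(1)\ge\mathbb E\frac{Q}{1+Q+Z}\ \mathbb E\frac{\delta Y}{1+\delta Y}.$$

For $t\le1$, the first factor in (15) has mean at most $\mathbb E[\delta Y/(1+\delta Y)]$, because $1+ZY$ has the law of $Y$. Hence $-tf'(t)\lesssim f(1)\lesssim\Delta_0$ for all $t>0$. It follows that

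$$0\le f(w)-f(W)\lesssim\Delta_0\,\min\{\log(W/w),\ 1+\log^-w\}.$$

The minimum tends to $0$ almost surely by (14), and it is at most $1+\log(1+B_{-1})$. Dominated convergence proves a).

#### 3) Two moment estimates

**Lemma 8.** *Let $s\in(0,\alpha)$ be a non-integer and $k=\lfloor s\rfloor$. For $1\le i\le k$, the moment $\mu_i=\mathbb E(\delta w)^i$ equals a rational function of $\delta$ with no pole at $0$, plus $O(\delta^s)$. The rational function depends on $s$ only through $k$.*

*Proof.* Uniformly in $v\ge0$,

$$\Big(\frac v{1+v}\Big)^i=\sum_{j=i}^k\binom{-i}{j-i}v^j+O(v^s).$$

Take $v=\delta x$. Then $v/(1+v)$ has the law of $\delta w$, and $\mathbb Ev^s\le\delta^s\mathbb EX^s$. Also

$$\mathbb Ev^j=\sum_{l=0}^j\binom jl\mathbb E[Z^lQ^{j-l}]\,\delta^{j-l}\mu_l,\qquad\mu_0=1.\tag{16}$$

We obtain a linear system for $(\mu_1,\dots,\mu_k)$ with coefficients polynomial in $\delta$ and an error $O(\delta^s)$. At $\delta=0$ its matrix is triangular, with diagonal entries $1-\mathbb EZ^i>0$. Inverting it for small $\delta$ proves the lemma. ∎

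Part c) follows by inserting (16) in

$$\Delta=\mathbb E\log(1+v)=\sum_{j=1}^k(-1)^{j-1}\mathbb Ev^j/j+O(\delta^s).$$

**Lemma 9.** *If $r>0$, $0<\tau\le1$ and $r+\tau<\alpha$, then $D_r:=\mathbb E[W^r-w^r]\lesssim\delta^\tau$.*

*Proof.* By stationarity, $D_r=\mathbb E[X^r-x^r]+\mathbb E[x^r-w_0^r]$. The second term is $O(\delta^\tau)$, since

$$x^r-w_0^r\le x^r\min(1,r\delta x)\lesssim\delta^\tau X^{r+\tau}.$$

For the first term, write $X^r-x^r=r\int_w^WZ(Q+Zt)^{r-1}dt$.

If $r\le1$, this is at most $Z^r(W^r-w^r)$, so $(1-\mathbb EZ^r)D_r\lesssim\delta^\tau$.

If $r>1$, then for any $\eta>0$ it is at most

$$(1+\eta)Z^r(W^r-w^r)+c(\eta)ZQ^{r-1}(W-w).$$

Choose $\eta$ with $(1+\eta)\mathbb EZ^r<1$ and use the case $r=1$. ∎

#### 4) Proof of b)

Let $k=\lceil\alpha\rceil-1$ and $s\in(k,\alpha)$. Write

$$h(t):=\mathbb E\log(1+tY)=\sum_{j=1}^k\frac{(-1)^{j-1}}j\,\mathbb E[Y^j]\,t^j+h_1(t).$$

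The corresponding Taylor remainder of $\log(1+u)$ has derivative $(-u)^k/(1+u)$. Its second derivative is therefore $O(u^{s-2})$ on $(0,\infty)$, and so $|h_1''(t)|\lesssim t^{s-2}$. By Lemma 7,

$$\Delta-\Delta_0=\mathbb E[h(\delta Q+\delta Zw)-h(\delta Zw)]-\mathbb E[h(\delta Q+\delta ZW)-h(\delta ZW)].$$

Consider a monomial $t^j$ of $h$. In the first expectation it contributes (16) without the term $l=j$. Every remaining term carries a factor $\delta$, so by Lemma 8 the contribution is a rational function, regular at $0$, plus $O(\delta^{s+1})$. In the second expectation the monomial contributes a multiple of $\delta^j$.

The contribution of $h_1$ is $O(\delta^sI)$, where

$$I=\mathbb E\int_{Zw}^{ZW}\!\!\int_0^Q(u+t)^{s-2}\,dt\,du .$$

We bound $I$ using Lemma 9 and Hölder's inequality.

- If $s<1$, fix $0<\eta<\min(s,\alpha-s)$. The inner integral is $\lesssim u^{s-1}\min(1,Q/u)\le Q^{s-\eta}u^{\eta-1}$. Thus $I\lesssim\mathbb E[Q^{s-\eta}Z^\eta]\,D_\eta\lesssim\delta^s$.
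- If $1<s<2$, the inner integral is at most $Qu^{s-2}$. Thus $I\lesssim D_{s-1}\lesssim\delta$.
- If $s>2$, it is $\lesssim Qu^{s-2}+Q^{s-1}$. Thus $I\lesssim D_{s-1}+D_1\lesssim\delta$.

Hence $\Delta-\Delta_0$ is a fixed rational function, which is zero if $k=0$, plus $O(\delta^{s+\min(s,1)})$. Take for $p$ its Taylor polynomial of degree $\lceil\alpha\rceil$, and take $s$ close to $\alpha$. ∎

### C. Proof of Theorem 3

Put $k_X(u)=\mathbb P(ZW<e^u\le X)$ and $k_Y(u)=\mathbb P(Y-1<e^u\le Y)$. Then

$$U(s)=s\int e^{su}k_X(u)\,du,\qquad V(s)=s\int e^{su}k_Y(u)\,du.\tag{17}$$

For real $s>0$ we have $(q+u)^s-u^s\lesssim q^s+qu^{s-1}\mathbf 1_{s>1}$. Hence $V(s)$ is finite for $0<s<\alpha+1$. So is $U(s)$ in that range, provided $\mathbb EZ^s+\mathbb EQ^s<\infty$. By (17), both are $O(|s|)$ on the corresponding vertical lines.

Let $n=\lfloor\alpha\rfloor+1$ and $\varphi(t)=(t/(1+t))^n$. Differentiating (5) gives

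$$\delta^n\Delta_0^{(n)}(\delta)=(-1)^{n-1}(n-1)!\,F(\delta),\qquad F(\delta)=\mathbb E[\varphi(\delta XY)-\varphi(\delta ZWY)]\ge0.\tag{18}$$

For $0<\operatorname{Re}s<n$, the Mellin transform of $\varphi$ is

$$\hat\varphi(s)=\int_0^\infty\varphi(t)t^{-s-1}dt=\frac{\Gamma(s)\Gamma(n-s)}{(n-1)!}.$$

It decays exponentially on vertical lines.

**Lemma 10.** *We have*

$$(n-1)!\,F(\delta)=\sum_{s\in\mathcal S}\Gamma(s+1)\Gamma(n-s)K(s)\delta^s+o(\delta^\alpha).$$

*Under the hypotheses of Theorem 3c), the error is $O(\delta^{\alpha+\eta})$.*

*Proof.* We use the key renewal theorem on the line [20, XI.1 and XI.9] in the following form. Let $S_j$ be a random walk with mean step $m\in(0,\infty]$. Let $z$ be continuous with $\sum_l\sup_{[l,l+1]}|z|<\infty$. As $t\to\infty$, the mean of $\sum_{j\ge0}z(S_j-t)$ equals

- $m^{-1}\int z+o(1)$ for a non-arithmetic walk;
- $(d/m)\sum_{l\in\mathbb Z}z(ld-t)+o(1)$ for a walk of span $d$.

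Put $\chi(v)=\varphi(e^v)$ and $S_j=\log(Z_1\cdots Z_j)$. By independence,

$$F(e^{-t})=\int k_X(u)\,\mathbb E\chi'(u+\log Y-t)\,du .$$

We have $e^{S_j}(Y_j-1)=e^{S_{j+1}}Y_{j+1}\to0$ almost surely. So for every real $c$,

$$\chi'(c+\log Y)=\sum_{j\ge0}\int_{\log(Y_j-1)}^{\log Y_j}\chi''(c+S_j+u')\,du'.$$

Here $Y_j$ is independent of $S_j$. Fubini's theorem applies because $\chi''$ is integrable and $\int k_X=\mathbb E\log(1+1/(AW))<\infty$.

Let $\tilde{\mathbb E}$ refer to the law under which each step is tilted by $Z^\alpha$. Its mean step is $m$, and we get

$$F(e^{-t})=e^{-\alpha t}\sum_{j\ge0}\tilde{\mathbb E}z(S_j-t),\qquad z(v)=e^{-\alpha v}\iint k_X(u)k_Y(u')\chi''(v+u+u')\,du\,du'.$$

Since $n>\alpha$, the function $e^{-\alpha v}\chi''(v)$ decays exponentially at both ends. By (17), $z$ is an integral of its translates against a finite measure. So $z$ meets the hypotheses of the renewal theorem. For $\operatorname{Re}s=\alpha$,

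$$\int z(v)e^{-(s-\alpha)v}dv=\frac{U(s)}s\,\frac{V(s)}s\,s^2\hat\varphi(s).$$

This proves the non-arithmetic case. In the arithmetic case, these integrals with $s\in\mathcal S$ are the Fourier coefficients of the continuous periodic function $d\sum_lz(ld-t)$. They are absolutely summable, which proves the first assertion.

Now assume (Cr). Whenever $\mathbb EZ^u<\infty$ and $b>0$,

$$\sup_{|t|\ge b}|\mathbb EZ^{u+it}|<\mathbb EZ^u.\tag{19}$$

Otherwise $\zeta_jZ^{it_j}\to1$ in probability for some $|t_j|\ge b$ and constants $|\zeta_j|=1$. Taking integer powers that grow slowly enough would contradict (Cr).

Since $V(s)=(1-\mathbb EZ^s)\mathbb EY^s$ for $0<\operatorname{Re}s<\alpha$, Mellin inversion gives

$$F(\delta)=\frac1{2\pi i}\int_{\operatorname{Re}s=\alpha/2}\hat\varphi(s)\frac{U(s)V(s)}{1-\mathbb EZ^s}\,\delta^s\,ds.$$

The extra moments make $U$, $V$ and $\mathbb EZ^s$ analytic slightly beyond $\operatorname{Re}s=\alpha$, and make the derivative of $\mathbb EZ^s$ bounded there. By (19), for small $\eta$ the only zero of $1-\mathbb EZ^s$ in $\alpha/2\le\operatorname{Re}s\le\alpha+\eta$ is the simple zero at $\alpha$. Away from that point, $|1-\mathbb EZ^s|$ is bounded below in the strip.

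Moving the contour to $\operatorname{Re}s=\alpha+\eta$ gives $F(\delta)=\hat\varphi(\alpha)U(\alpha)V(\alpha)\delta^\alpha/m+O(\delta^{\alpha+\eta})$. ∎

*Proof of Theorem 3.* Suppose $\alpha$ is not an integer. The reflection formula gives

$$\delta^n\frac{d^n}{d\delta^n}\frac{\pi\delta^s}{\sin\pi s}=(-1)^{n-1}\Gamma(s+1)\Gamma(n-s)\delta^s .$$

By (18) and Lemma 10, the difference between $\Delta_0$ and the singular sum has $n$-th derivative $o(\delta^{\alpha-n})$. Since $\alpha-n>-1$, we may integrate $n$ times from $0$. The difference is therefore a polynomial plus $o(\delta^\alpha)$. Theorem 2b) transfers this to $\Delta$, and Theorem 2c) identifies the coefficients.

For the sign, note that the sum in Lemma 10 is nonnegative, by periodicity and $F\ge0$. If $m<\infty$, it does not vanish identically on any period. The singular sum is obtained from it by multiplying by $(-1)^{n-1}\delta^{-n}$ and integrating $n$ times from $0$. This proves a).

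If $\alpha$ is an integer, then $n=\alpha+1$ and

$$\delta\,\Delta_0^{(\alpha+1)}(\delta)=(-1)^\alpha\alpha!\,K(\alpha)+\omega(\log\delta)+o(1),$$

where $\omega$ is continuous and periodic with mean zero. One integration gives

$$\Delta_0^{(\alpha)}(\delta)=(-1)^{\alpha-1}\alpha!\,(K(\alpha)+o(1))\log(1/\delta).$$

Integrating $\alpha$ more times and using Theorem 2 proves b). The same integrations with the improved error of Lemma 10 prove c). ∎

### D. Proof of Theorem 4

Put $L=\log(1/\delta)$. The chain $\log w_n$ behaves like a centered random walk confined by soft boundaries near $0$ and $L$. We treat both boundaries with one lemma.

#### 1) A common form for the two boundaries

Let $(G,R,T)$ be positive random variables with square-integrable logarithms, such that $\mathbb E\log G=0$ and $\mathbb E\log^2G=\sigma^2>0$. For each $\delta$, let $w>0$ be independent of this triple, with $\log w$ square-integrable. Define $x$ and $w'$ by

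$$x=Gw+R,\qquad 1/w'=1/x+\delta T,\tag{20}$$

and suppose that $w'$ has the law of $w$. Put

$$\ell=\mathbb E\log\frac x{Gw}=\mathbb E\log\frac x{w'},\qquad q=\mathbb E[\log^2x-\log^2(Gw)].$$

Under (M$_2$), the chain (10) provides two such systems.

- (I) $(G,R,T)=(Z,Q,1)$ and $w=w_{-1}$.
- (II) $(G,R,T)=(1/Z,1/Z,Q)$ and $w=1/(\delta x_{-1})$. Here $1+w=1/(\delta w_{-1})$, so $w'=1/(\delta x_0)$.

In both, $\ell=\Delta$ by (12). Independence and $\mathbb E\log Z=0$ give

$$q_{\rm I}=\mathbb E[\log^2x_0-\log^2w_0]-\sigma^2,\qquad q_{\rm II}=\mathbb E[\log^2(\delta w_0)-\log^2(\delta x_0)].$$

Adding these yields the exact identity

$$2L\Delta=\sigma^2+q_{\rm I}+q_{\rm II}.\tag{21}$$

We use the following theorem of Babillot, Bougerol and Elie [19]. Suppose that $\mathbb E\log G=0$, that $G\not\equiv1$, that $|\log G|+\log^+|R|$ has a finite moment of order greater than $2$, and that the maps $t\mapsto Gt+R$ have no common fixed point. Then this recursion has a nonzero invariant Radon measure on $\mathbb R$, unique up to a constant factor. In our setting there is no common fixed point, because $R>0$ while $1-G$ takes both signs.

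**Lemma 11.** *Consider a system (20) with $\ell\to0$.*

i) *$q\to0$.*

*Assume in addition that $\ell\gtrsim1/L$.*

ii) *If $\log G,\log R,\log T$ have finite third absolute moments, then*
$$\frac q\ell\to\kappa(G,R):=\int\mathbb E[\log^2(Gt+R)-\log^2(Gt)]\,\rho(dt).$$
*Here $\rho$ is the invariant measure, which lives on $(0,\infty)$ and is normalized by $\int\mathbb E\log(1+R/(Gt))\,\rho(dt)=1$.*

iii) *If $G$ satisfies (Cr), and $G,R,T$ and their reciprocals have a finite moment of positive order, then $q=\kappa(G,R)\ell+O(\delta^\eta)$ for some $\eta>0$.*

iv) *If $\mathbb E[\log^+R\,(\log^+(R/G))^2]<\infty$, then $q/\ell$ is bounded above. If also $\mathbb E(\log^-G)^3=\infty$, then $q/\ell\to-\infty$.*

Proposition 1, part i) and (21) give $L\Delta\to\sigma^2/2$. In particular $\ell\gtrsim1/L$ in both systems. Parts ii), iii) and iv), inserted in (21), then give Theorem 4b), c) and d) respectively, with

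$$\kappa=-\tfrac12\big[\kappa(Z,Q)+\kappa(1/Z,1/Z)\big].$$

It remains to prove the lemma and to treat the case $\sigma^2=\infty$.

#### 2) Proof of i) and local bounds

Choose $b\in(0,1]$ with $\mathbb P(R/G\ge b)>0$. Since $\log(1+b/w)\ge b\log(1+1/w)$,

$$\mathbb E\log(1+1/w)\lesssim\ell.\tag{22}$$

Thus $w\to\infty$ in probability, and $\log^2x-\log^2(Gw)\to0$ in probability. Considering separately $u\ge\max(1,R)$ and its complement gives

$$|\log^2(u+R)-\log^2u|\lesssim1+\log^2R+(\log^-u)^2 .$$

With $u=Gw$, the right side is uniformly integrable, because $1/w'\le1/R+T$. This proves i).

Next let $g(t)=\mathbb E(t+\log G)_+-t_+$. This function is continuous and nonnegative, with $g(0)>0$ and $\int g=\sigma^2/2$. For $t\ge0$ it equals $\mathbb E(\log^-G-t)_+$. Define

$$\theta_-(u)=\mathbb E[(\log x-u)_+-(\log(Gw)-u)_+],\qquad\theta_+(u)=\mathbb E[(\log x-u)_+-(\log w'-u)_+].$$

Both lie in $[0,\ell]$. Since $w'$ has the law of $w$,

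$$\mathbb Eg(\log w-u)=\theta_+(u)-\theta_-(u)\le\ell.\tag{23}$$

Let $\rho_\delta$ be the law of $w$ divided by $\ell$. By (22) and (23),

$$\sup_{t>0}\rho_\delta([t,et])\lesssim1,\qquad\int\log(1+1/t)\,\rho_\delta(dt)\lesssim1.\tag{24}$$

When $\ell\gtrsim1/L$, splitting at $T=\delta^{-1/2}$ and using $\mathbb E\log^2T<\infty$ also gives, for each fixed $b>0$,

$$\mathbb E\log(1+b\delta T)=o(1/L)=o(\ell).\tag{25}$$

*The case $\sigma^2=\infty$.* Formulas (22) and (23) use only first logarithmic moments, so they hold for system (I) under (M$_1$). There $\log w\le L$, and $\mathbb P(w\ge1)\to1$. Integrating (23) over $u\in[-L,2L]$ gives

$$3L\Delta\ge\mathbb P(w\ge1)\int_{-L}^Lg\to\infty.$$

This completes Theorem 4a).

#### 3) Proof of ii)

For $b<1/e$, let $\psi_b(t)=\log^2t\cdot\mathbf 1_{t<b}$, a nonincreasing function. We have $2w'\ge\min(x,1/(\delta T))$. Use $x\ge R$ when $w<1$, and $x\ge Gw$ when $w\ge1$. By (24) and $\ell\gtrsim1/L$,

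$$\int\psi_b(2t)\,\rho_\delta(dt)\lesssim\mathbb E[\log^2R;R<b]+\mathbb E[|\log G|^3;G<b]+\mathbb E[\log^3T;T>1/b].$$

The implied constant does not depend on $b$, so the left side tends to $0$ with $b$, uniformly in $\delta$.

By (24), every sequence $\delta\to0$ has a subsequence along which $\rho_\delta$ converges vaguely on $(0,\infty)$, say to $\rho$. The last estimate and (24) imply $\int\Phi\,d\rho_\delta\to\int\Phi\,d\rho$ for every continuous $\Phi$ such that

$$|\Phi(t)|\lesssim1+\log^2t\ \text{ on }(0,1],\qquad\sum_{j\ge0}\sup_{[e^j,e^{j+1}]}|\Phi|<\infty .$$

We apply this to

$$\Phi_1(t)=\mathbb E\log\Big(1+\frac R{Gt}\Big),\qquad\Phi_2(t)=\mathbb E[\log^2(Gt+R)-\log^2(Gt)],\qquad\Phi_3(t)=\mathbb E\phi(Gt+R),$$

where $\phi\in C_c^1(0,\infty)$.

To check summability, put $\Xi=1+|\log G|+|\log R|$. On $[e^j,e^{j+1}]$, the integrands of $\Phi_1$ and $\Phi_2$ are $\lesssim(\Xi+j)\log(1+e^{\Xi-j})$. The sum of these bounds over $j$ is $O(\Xi^3)$. Also $|\Phi_3(t)|\lesssim\mathbb P(Gt\le\max\operatorname{supp}\phi)$, which is summable along $t=e^j$.

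Since $\phi(x)$ is a bounded Lipschitz function of $1/x$, (25) gives $\mathbb E\phi(w')-\mathbb E\phi(x)=o(\ell)$. Therefore $\int\phi\,d\rho=\int\Phi_3\,d\rho$, so $\rho$ is invariant. It is finite near $0$, hence Radon on $\mathbb R$, and $\int\Phi_1\,d\rho=1$.

By [19], $\rho$ does not depend on the subsequence. Hence $q/\ell=\int\Phi_2\,d\rho_\delta\to\kappa(G,R)$. Note that $\rho$ inherits the bounds (24).

#### 4) Proof of iii)

Apply ii) to system (I) for the channel with $A=1/R$ and $B=G/R$. This gives a measure $\check\rho$ that satisfies (24), is invariant under $y\mapsto(y+R)/G$, and has $\int\mathbb E\log(1+R/y)\,\check\rho(dy)=1$. Define

$$\Theta(t)=\int\log(1+t/y)\,\check\rho(dy).$$

By (24), $0\le\Theta(t)\lesssim(1+\log^+t)^2$. The factorization

$$1+\frac{Gt+R}y=\Big(1+\frac Ry\Big)\Big(1+\frac{t}{(y+R)/G}\Big)$$

shows that $\mathbb E\Theta(Gt+R)=\Theta(t)+1$.

We next find the asymptotics of $\Theta'$. Fix a sufficiently small $c>0$, and let $\mathcal M(s)=\int y^{-s}\check\rho(dy)$. For real $s\in(0,2c]$, invariance and (24) give

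$$\mathcal M(s)\le\check\rho((0,1))\,\mathbb E(G/R)^s+\mathbb EG^s\int_{[1,\infty)}y^{-s}\check\rho(dy)<\infty .$$

For $0<\operatorname{Re}s\le2c$, invariance also gives

$$(1-\mathbb EG^s)\mathcal M(s)=\int\mathbb E\big[G^s\big((y+R)^{-s}-y^{-s}\big)\big]\check\rho(dy).$$

For $|\operatorname{Re}s|\le c/2$, the bound $\log(1+R/y)\lesssim(R/y)^c$ yields

$$|(y+R)^{-s}-y^{-s}|\lesssim|s|\,R^c(1+R)^{c/2}\,(y^{-c/2}+y^{-3c/2}).$$

So the last integral is analytic and $O(|s|)$ in the strip $|\operatorname{Re}s|<c/2$. By the normalization of $\check\rho$, it equals $-s+O(s^2)$ near $0$.

Also $1-\mathbb EG^s=-\sigma^2s^2/2+O(s^3)$. By (19) applied to $G$, the function $\mathcal M$ extends meromorphically to a strip $|\operatorname{Re}s|\le\eta<1$, with at most linear growth. Its only pole there is a simple one at $0$, with residue $2/\sigma^2$.

Mellin inversion and a shift of the contour to $\operatorname{Re}s=-\eta$ now give, uniformly in $t>0$,

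$$t\Theta'(t)=\frac1{2\pi i}\int_{\operatorname{Re}s=\eta}\frac\pi{\sin\pi s}\mathcal M(s)t^s\,ds=\frac{2\log t-\kappa'}{\sigma^2}+O(t^{-\eta})$$

for some constant $\kappa'$.

Thus $r(t)=\log^2t-\kappa'\log t-\sigma^2\Theta(t)$ satisfies $|r'(t)|\lesssim t^{-1-\eta}$. The equation for $\Theta$ gives

$$q-\kappa'\ell=\mathbb E[r(x)-r(w)]=\mathbb E[r(x)-r(w')].$$

The right side has absolute value $\lesssim\mathbb E[w'^{-\eta}-x^{-\eta}]\le\delta^\eta\,\mathbb ET^\eta$. Finally, $\kappa'=\kappa(G,R)$ by ii).

#### 5) Proof of iv)

Split $q=q^+-q^-$, where

$$q^+=\mathbb E[(\log^+x)^2-(\log^+(Gw))^2]=2\int_0^\infty\theta_-(u)\,du,\qquad q^-=2\int_{-\infty}^0(\ell-\theta_-(u))\,du\ge0 .$$

Since $\log^+x\le\log^+R+\log(1+Gw/R)$,

$$q^+\le2\,\mathbb E\Big[\Big(\log^+R+\log\big(1+\tfrac{Gw}R\big)\Big)\log\big(1+\tfrac R{Gw}\big)\Big].$$

By (24), uniformly in $b>0$,

$$\int\log(1+t/b)\log(1+b/t)\,\rho_\delta(dt)\lesssim1,\qquad\int\log(1+b/t)\,\rho_\delta(dt)\lesssim(1+\log^+b)^2.$$

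Taking $b=R/G$ gives $q^+\lesssim\ell$, which proves the first claim.

From (20), $\ell-\theta_+(u)\le\mathbb E\log(1+e^u\delta T)$. By (25), this is $o(\ell)$ uniformly for $u$ in bounded sets. Fix an integer $n$, integrate the equality in (23) over $u\in[0,n]$, and divide by $\ell$. Using (24) for $w>e^{2n}$, we obtain

$$n-o(1)-\frac{q^+}{2\ell}\le\frac{\sigma^2}2\rho_\delta((0,e^{2n}])+O\Big(n\sum_{j\ge n}g(j)\Big).$$

The series $\sum_{j\ge0} g(j)$ converges. Hence $\liminf_{\delta\to0}\rho_\delta((0,e^t])\gtrsim t$ for all large $t$.

Formula (23) also gives $\ell-\theta_-(u)\ge\mathbb Eg(\log w-u)$. Therefore

$$q^-/\ell\ge2\int_0^\infty g(t)\,\rho_\delta((0,e^t])\,dt .$$

Since $\int_0^\infty tg(t)\,dt=\mathbb E(\log^-G)^3/6=\infty$, Fatou's lemma gives $q^-/\ell\to\infty$. This proves Lemma 11 and Theorem 4. ∎

### E. Proof of Corollary 5

Conjugation by $\operatorname{diag}((-1)^j)$ reverses the off-diagonal signs of $J_M$ and preserves positivity. So $J_M\le2\operatorname{diag}(A_j+B_j)$, and the mean eigenvalue distribution of $J_M$ is stochastically dominated by the law of $2(A+B)$. Every limit point $N$ therefore satisfies

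$$\Delta(\delta)+\mathbb E\log B=\int\log(\delta+\lambda)\,N(d\lambda),$$

which determines $N$.

Let $n=\lfloor\alpha\rfloor+1$. By Theorem 2b), there is a polynomial $p_1$ of degree less than $n$ such that $E=\Delta-\Delta_0-p_1=O(\delta^\beta)$ for some $\beta>\alpha$. The last display and (5) show that $\delta^jE^{(j)}(\delta)$ is bounded near $0$ for each $j\ge1$.

Apply the interpolation inequality

$$\|h^{(n)}\|_\infty\lesssim\|h\|_\infty+\|h\|_\infty^{1-n/j}\|h^{(j)}\|_\infty^{n/j}$$

to $h(t)=E(\delta t)$ on $[1,2]$, with $j$ large. It gives $\delta^nE^{(n)}(\delta)=o(\delta^\alpha)$.

Put $\hat N(t)=\int e^{-t\lambda}N(d\lambda)$. By (18) and Lemma 10,

$$\int_0^\infty e^{-\delta t}t^{n-1}\hat N(t)\,dt=(n-1)!\int\frac{N(d\lambda)}{(\delta+\lambda)^n}\sim\Gamma(\alpha+1)\Gamma(n-\alpha)K(\alpha)\,\delta^{\alpha-n}.$$

Karamata's theorem [20, XIII.5] states that, for $c,r>0$, a positive measure on $[0,\infty)$ has Laplace transform $\sim c\,\Gamma(r+1)u^{-r}$ as $u\to0$ (respectively $\infty$) if and only if its distribution function is $\sim c\,t^r$ as $t\to\infty$ (respectively $0$).

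One application, together with the monotonicity of $\hat N$, gives $\hat N(t)\sim\Gamma(\alpha+1)K(\alpha)t^{-\alpha}$ as $t\to\infty$. A second gives $N([0,\lambda])\sim K(\alpha)\lambda^\alpha$. ∎
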